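\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\bM}{\mathbf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bk}{\mathbf k}
\newcommand{\bn}{\mathbf m}
\newcommand{\br}{\mathbf r}
\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\dist}{dist}

\title[The sharp half-wave Strichartz inequality]{The sharp Strichartz inequality for the half-wave equation up to dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

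\begin{document}

\begin{abstract}
We find the optimal constant and all extremizers of the Strichartz inequality for the half-wave equation with data in $\dot H^{1/2}(\R^d)$, for $4\le d\le 7$. This proves the one-sheeted form of Foschi's conjecture in these dimensions, where the Lebesgue exponent is not an even integer. We also bound the deficit from below by the squared distance from the extremizers. The proofs use the Penrose transform and the second variation at an unknown extremizer. The dimensions six and seven, where the exponent is less than three, are reached through a new weighted lower bound for the Riesz transform of a half-wave.
\end{abstract}

\maketitle

\section{Introduction}

Let $u=e^{it\sqrt{-\Delta}}g$ be the solution of the half-wave equation on $\R^{1+d}$, $d\ge2$, with complex initial datum $g$, and let $\|g\|_{\dot H^{1/2}}=\|(-\Delta)^{1/4}g\|_{L^2}$. The inequality of Strichartz \cite{Str} reads
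\begin{equation}\label{eq:str}
\|e^{it\sqrt{-\Delta}}g\|_{L^p(\R^{1+d})}\le C\|g\|_{\dot H^{1/2}(\R^d)},\qquad p=2\,\frac{d+1}{d-1}.
\end{equation}
Equivalently, it is the $L^2$ Fourier extension inequality for the one-sheeted cone. Foschi \cite{Fos} found the best constant for $d=2$ and $d=3$. The extremizers are the nonzero elements of
\[
\bM=\bigl\{g:\ \hat g(\xi)=c|\xi|^{-1}e^{z_0|\xi|+z\cdot\xi},\ \ c,z_0\in\C,\ z\in\C^d,\ |\Re z|<-\Re z_0\bigr\},
\]
which is generated from $(1+|x|^2)^{-(d-1)/2}$ by the symmetries of \eqref{eq:str}. His proof uses the fact that $p=6$ and $p=4$ are even integers, and this happens in no other dimension.

Foschi conjectured that the same function is extremal for the full wave equation in every dimension. Negro \cite{Neg} disproved this for even $d$. The obstruction is absent for half-waves: the elements of $\bM$ are local extremizers of \eqref{eq:str} for all $d\ge2$, by work of Gon\c calves and Negro \cite{GN}. It is expected that they are global extremizers, but to our knowledge no case with $d\ge4$ has appeared in the literature; see \cite{NOT,NOST}. Our main result is the following.

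\begin{thm}\label{thm:main}
Let $4\le d\le7$. Then \eqref{eq:str} holds with
\[
C=\mathcal C_d:=\Bigl(\frac{2}{d-1}\Bigr)^{1/2}\pi^{1/p}\,|\Sp^d|^{-\frac1{d+1}},
\]
and there is equality if and only if $g\in\bM$.
\end{thm}

We do not settle the conjecture for $d\ge8$; Remark~\ref{rem:limit} says what is missing. In the dimensions of Theorem~\ref{thm:main} we also obtain the remainder term that was found in \cite{Neg} for the wave equation on $\R^{1+3}$, following the work of Bianchi and Egnell \cite{BE} on the Sobolev inequality. The distance is taken in $\dot H^{1/2}$.

\begin{thm}\label{thm:stab}
Let $4\le d\le7$. There is $c>0$ such that, for all $g\in\dot H^{1/2}(\R^d)$,
\[
c\dist(g,\bM)^2\le \mathcal C_d^2\|g\|_{\dot H^{1/2}}^2-\|e^{it\sqrt{-\Delta}}g\|_{L^p}^2\le\mathcal C_d^2\dist(g,\bM)^2 .
\]
\end{thm}

For real solutions of the full wave equation, Theorem~\ref{thm:main} gives the sharp inequality on average over the phase shifts; see Corollary~\ref{cor:real}.

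To prove Theorem~\ref{thm:main} we take an arbitrary extremizer, centre it by a conformal transformation, and test its second variation. This strategy is that of Frank and Lieb \cite{FL} for Hardy--Littlewood--Sobolev inequalities, and the centring goes back to Hersch \cite{Her}. Tang and Xu \cite{TX} have recently used the second variation for non-even exponents above the Stein--Tomas endpoint on $\Sp^2$.

In \cite{FL} the test functions are products of the extremizer with coordinate functions. Here such products are not solutions, and correcting them brings in the Riesz transform $Ru$. For an extremizer $u$ of high frequency, the second variation says roughly that
\begin{equation}\label{eq:heur}
\int|u|^{p-2}|Ru|^2\le(3-p)\int|u|^p .
\end{equation}
This is absurd if $p>3$. For $d\ge6$, however, we have $p<3$, and \eqref{eq:heur} can only be contradicted by showing that $Ru$ is large where $u$ is large. The $L^p$ theory of the Riesz transform gives no such information, and nothing is known a priori about the weight $|u|^{p-2}$. The main step of the paper is a lower bound for the left-hand side of \eqref{eq:heur}, Theorem~\ref{thm:weighted}. Its proof continues the solution to complex times and combines an identity of Hardy--Stein type \cite{Ste} with a null Lagrangian of the wave equation. The use of an auxiliary function with a controlled Laplacian is in the tradition of Pichorides \cite{Pic} and Burkholder \cite{Bur}.

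The second section contains the variational conditions in abstract form. In the third we pass to the Einstein cylinder and centre the extremizers. The weighted lower bound is proved in the fourth section, Theorem~\ref{thm:main} in the fifth, and its consequences in the sixth.

\section{Abstract variational conditions}

In this section $\cH$ is a complex Hilbert space of functions, continuously embedded in $L^p$ of some measure space, where $p=2q=2+2\eps>2$. The scalar product is linear in the first entry. We put $S=\sup_{\|f\|=1}\int|f|^p$, and call a unit vector attaining this supremum an \emph{extremizer}.

\begin{prop}\label{prop:abs}
Let $f$ be an extremizer with $f\ne0$ almost everywhere, and let $\mu$ be the probability measure with density $|f|^p/S$. Then
\begin{equation}\label{eq:EL}
\int\frac vf\,d\mu=\langle v,f\rangle,\qquad\forall v\in\cH .
\end{equation}
If $v,w\in\cH$ and $\langle v,f\rangle=0$, then
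\begin{equation}\label{eq:second}
\int\Bigl(q\Bigl|\frac vf\Bigr|^2+q\Bigl|\frac wf\Bigr|^2+2\eps\Re\frac{vw}{f^2}\Bigr)d\mu\le\|v\|^2+\|w\|^2+\eps|\langle w,f\rangle|^2 .
\end{equation}
Moreover, any finite family $v_j\in\cH$ satisfies
\begin{equation}\label{eq:vector}
\int\Bigl(\sum_j|v_j|^2\Bigr)^q\le S\Bigl(\sum_j\|v_j\|^2\Bigr)^q .
\end{equation}
\end{prop}

\begin{proof}
For $h\in\cH$, the function $s\mapsto S\|f+sh\|^p-\int|f+sh|^p$ is nonnegative, vanishes at $s=0$, and is $C^2$ near that point because $p>2$. Its first derivative, for $h=v$ and $h=iv$, gives \eqref{eq:EL}. Its second derivative gives
\[
\int\Bigl(q\Bigl|\frac hf\Bigr|^2+\eps\Re\frac{h^2}{f^2}\Bigr)d\mu\le\|h\|^2+2\eps(\Re\langle h,f\rangle)^2 .
\]
Averaging the cases $h=v+w$ and $h=i(v-w)$ yields \eqref{eq:second}. Finally, \eqref{eq:vector} is the triangle inequality in $L^q$.
\end{proof}

\section{Notation and preliminaries}

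From now on $d\ge4$ and
\[
\lambda=\frac{d-1}2,\qquad\eps=\frac1\lambda,\qquad q=1+\eps,\qquad p=2q .
\]
An integral without an indicated domain is taken over the points $(T,X)\in\Sp^1\times\Sp^d$, where $\Sp^1=\R/2\pi\mathbb Z$. The measure is the normalized product measure, unless another is displayed. We let $\cH$ be the Hilbert space of the functions
\[
f(T,X)=\sum_{\ell\ge0}e^{i\ell T}Y_\ell(X),\qquad\|f\|^2=\sum_{\ell\ge0}(1+\eps\ell)\int|Y_\ell|^2<\infty,
\]
where $Y_\ell$ is a complex spherical harmonic of degree $\ell$. We write $N=-i\partial_T$, and $\nabla=(\nabla_0,\dots,\nabla_d)$ for the gradient on $\Sp^d\subset\R^{d+1}$. The dot product on $\C^{d+1}$ is bilinear. On $\cH$ we have $-\Delta_{\Sp^d}=N(N+2\lambda)$. A nonzero $f\in\cH$ is nonzero almost everywhere, because $f(\cdot,X)$ is a nonzero element of the Hardy space $H^2$ for almost every $X$.

The Penrose transform sends $(t,r\omega)\in\R^{1+d}$ to the point $(T,X)$ given by
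\[
T\pm R=2\arctan(t\pm r),\qquad X=(\cos R,\omega\sin R).
\]
With $\Omega=\cos T+\cos R$, the formula
\[
e^{it\sqrt{-\Delta}}g=\Omega^\lambda e^{i\lambda T}f(T,X)
\]
defines an isomorphism $g\leftrightarrow f$ between $\dot H^{1/2}(\R^d)$ and $\cH$, and
\begin{equation}\label{eq:penrose}
\|g\|_{\dot H^{1/2}}^2=\lambda|\Sp^d|\,\|f\|^2,\qquad\|e^{it\sqrt{-\Delta}}g\|^p_{L^p(\R^{1+d})}=\pi|\Sp^d|\int|f|^p ;
\end{equation}
see \cite[\S3]{Neg} and \cite[\S3]{GN}. The second identity holds for even $d$ as well, since $f(T+\pi,-X)=f(T,X)$. The datum $2^\lambda(1+|x|^2)^{-\lambda}$ corresponds to $f=1$. We keep the symbol $\bM$ for the image of $\bM$ in $\cH$, and we use the notation of Section~2. By \eqref{eq:penrose}, Theorem~\ref{thm:main} says that $S=1$ and that every extremizer lies in $\bM$.

For $0\le j\le d$ we define, on finite sums,
\begin{equation}\label{eq:PK}
P_jF=e^{iT}\bigl(X_j(N+2\lambda)F-\nabla_jF\bigr),\qquad K_jF=e^{-iT}\bigl(X_jNF+\nabla_jF\bigr).
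\end{equation}
Let $F=e^{i\ell T}Y(X)$, with $Y$ a homogeneous harmonic polynomial of degree $\ell$. Then
\[
P_jF=e^{i(\ell+1)T}\bigl((2\ell+2\lambda)X_jY-|X|^2\partial_jY\bigr),\qquad K_jF=e^{i(\ell-1)T}\partial_jY,
\]
and the two polynomials that appear are harmonic. Thus $P_j$ raises the degree by one and $K_j$ lowers it by one. It follows from \eqref{eq:PK} and $X\cdot\nabla F=0$ that $K_j$ is the formal adjoint of $P_j$ in $\cH$, and that for such $F$
\begin{equation}\label{eq:norms}
\begin{split}
\sum_j\|P_jF\|^2&=2(\ell+2\lambda)(\ell+\lambda+1)\|F\|^2,\\
\sum_j\|K_jF\|^2&=2\ell(\ell+\lambda-1)\|F\|^2 .
\end{split}
\end{equation}
In particular $R_j:=P_j(N+2\lambda)^{-1}$ is bounded on $\cH$.

Both $\|f\|$ and $\int|f|^p$ are invariant under unimodular constants, under the dilations and the Poincar\'e transformations of $\R^{1+d}$, under the rotations of $\Sp^d$, and under the translations in $T$. These generate a group $\mathcal G$ of unitary operators, which is the usual action of the conformal group of Minkowski space. We need three standard facts about it.

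\begin{enumerate}
\item[(a)] $\bM$ is the set of scalar multiples of the $\mathcal G$-orbit of $1$. Indeed, the maximal compact subgroup $\mathrm{SO}(2)\times\mathrm{SO}(d+1)$ fixes the line $\C1$, and the quotient by it is the forward tube, on which dilations and Poincar\'e transformations act transitively \cite[Ch.~X]{FK}.
\item[(b)] $\bM$ is weakly sequentially closed. Indeed, unit vectors of $\bM$ tend weakly to zero when their parameters $(z_0,z)$ leave every compact subset of the tube; compare \cite[\S5]{Neg}.
\item[(c)] For $c\in\C$, the operator $cP_j-\bar cK_j$ is the restriction to finite sums of the generator of a one-parameter subgroup of $\mathcal G$. Indeed, $t\partial_t+r\partial_r=\sin T\cos R\,\partial_T+\cos T\sin R\,\partial_R$, which shows that the dilations are generated by $\frac12(P_0-K_0)$. The other cases follow by conjugating with rotations and translations in $T$.
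\end{enumerate}

We also use the following compactness theorem of Ramos \cite{Ram}. For the one-sheeted cone it is contained in \cite[Theorem~1.1]{NOST}, whose hypothesis holds at this exponent by \cite{Wol}.

\begin{thm}\label{thm:compact}
If $\|f_n\|=1$ and $\int|f_n|^p\to S$, then there are $\Gamma_n\in\mathcal G$ such that a subsequence of $\Gamma_nf_n$ converges in $\cH$. In particular, extremizers exist.
\end{thm}

We say that $f$ is \emph{centred} if $\langle R_jf,f\rangle=0$ for all $j$. The first step of the next proof is a weak version of the regularity argument of Christ and Shao \cite{CS}.

\begin{lem}\label{lem:centre}
The closure of the $\mathcal G$-orbit of any extremizer contains a centred extremizer.
\end{lem}

\begin{proof}
Let $h(\ell)=\sum_{0\le i<\ell}(i+2\lambda)^{-1}$ and $E(f)=\langle h(N)f,f\rangle\in[0,\infty]$.

\emph{Step 1}: We show that $E(f)<\infty$ for an extremizer $f$. Let $\Pi_L$ be the projection onto the degrees $\ell\le L$, let $b(L)=\|f-\Pi_Lf\|$, and put $n=d+2$. The weight $W=|f|^{p-2}/S$ lies in $L^{\lambda+1}\subset L^2$. Write $W=W_1+W_2$, with $W_1$ bounded and $S^{2/p}\|W_2\|_{\lambda+1}\le1/n$. For $L\ge1$ and $v=f-\Pi_{L^n}f$, equation \eqref{eq:EL} gives
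\[
\|v\|^2=\int Wv\,\overline{\Pi_Lf}+\int(W_1+W_2)\,v\,\overline{(f-\Pi_Lf)} .
\]
Now $\|\Pi_Lf\|_\infty\le CL^{d/2}$ and $\|v\|_2\le CL^{-n/2}\|v\|$. So H\"older's inequality yields $b(L^n)\le C/L+b(L)/n$. Hence $n^jb(2^{n^j})$ is bounded in $j$, and $b(L)\le C/\log L$ for $L\ge2$. Therefore $E(f)=\sum_\ell b(\ell)^2/(\ell+2\lambda)$ is finite.

\emph{Step 2}: Since $h(\ell)\to\infty$, the sublevel sets of $E$ in the unit sphere are compact. So $E$ attains its minimum on the closure of the orbit, at an extremizer that we again call $f$. Let $f^s$ be its image under the one-parameter group in (c). For an integer $L$, put $h_L=\min(h,h(L))$. Then $h_L(N)$ differs from a constant by an operator of finite rank, and $[h_L(N),P_j]=R_j\Pi_{L-1}$. Hence
\[
\langle h_L(N)f^s,f^s\rangle-\langle h_L(N)f,f\rangle=2\Re\Bigl(c\int_0^s\langle R_j\Pi_{L-1}f^\tau,f^\tau\rangle\,d\tau\Bigr).
\]
Letting $L\to\infty$, we find that $E(f^s)$ is differentiable, with derivative $2\Re(c\langle R_jf,f\rangle)$ at $s=0$. By minimality this vanishes for every $c\in\C$.
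\end{proof}

We end the section with the substitute for the Riesz transform. To $f\in\cH$ we associate
\[
F=(N+2\lambda)^{-1}f,\qquad\bv=DF,\qquad\text{where }D=-i\nabla .
\]
With $D\cdot$ denoting $-i$ times the divergence on $\Sp^d$, we have
\begin{equation}\label{eq:system}
(N+2\lambda)\bv=Df,\qquad D\cdot\bv=Nf .
\end{equation}
If $\|f\|=1$, we regard the degree $\ell$ as a random variable with law $(1+\eps\ell)\int|Y_\ell|^2$ and expectation $\E$, and we put
\[
\rho=\frac\ell{\ell+2\lambda},\qquad\delta=\E\rho,\qquad V=\E\rho^2-\delta^2,\qquad\Theta=\E\rho(1-\rho).
\]
Then $V=\delta(1-\delta)-\Theta\le\delta$, and $\delta=0$ if and only if $f$ is constant. The functions $L_{jk}F=X_j\nabla_kF-X_k\nabla_jF$ belong to $\cH$, with $\sum_{j<k}|L_{jk}F|^2=|\bv|^2$ and $\sum_{j<k}\|L_{jk}F\|^2=\delta$. So \eqref{eq:vector} gives
\begin{equation}\label{eq:vp}
\int|\bv|^p\le S\delta^q .
\end{equation}

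\section{A weighted lower bound}

In this section $f$ need not be an extremizer. For $s\ge0$ we write $f_s=e^{-sN}f$, and we set $\kappa=24\lambda/5$.

\begin{thm}\label{thm:weighted}
Let $4\le d\le7$ and let $A,B$ be as in Table~\ref{tab}. For all $f\in\cH$,
\begin{equation}\label{eq:weighted}
\int|f|^{p-2}|\bv|^2+B\int|\bv|^p\ge A\Bigl(\int|f|^p-\int_0^\infty\kappa e^{-\kappa s}\int|f_s|^p\,ds\Bigr).
\end{equation}
\end{thm}

\begin{table}[ht]
\centering
\begin{tabular}{ccccc}
\toprule
$d$&$4$&$5$&$6$&$7$\\
\midrule
$\eps$&$2/3$&$1/2$&$2/5$&$1/3$\\
$\beta$&$1/5$&$1/6$&$1/10$&$7/80$\\
$\theta$&$1/4$&$1/4$&$1/5$&$1/5$\\
$\sigma$&$1/5$&$1/8$&$0.11$&$0.057$\\
\midrule
$e_1$&$5/9$&$3/8$&$0.244$&$17/90$\\
$e_2$&$1/3$&$1/8$&$0.076$&$1/30$\\
$n_1$&$1/9$&$1/16$&$0.06904$&$43/900$\\
$n_2$&$1/9$&$1/16$&$0.02104$&$13/900$\\
$\sigma_1\le$&$0.154$&$1/24$&$0.108$&$0.0567$\\
$\sigma_2\le$&$0.198$&$1/8$&$0.032$&$0.0503$\\
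\midrule
$q^2(1+\beta)$&$10/3$&$21/8$&$2.156$&$29/15$\\
$A$&$0.24$&$0.333$&$0.412$&$0.487$\\
$B$&$0.075$&$0.096$&$0.093$&$0.104$\\
\bottomrule
\end{tabular}
\medskip
\caption{The parameters. The middle block is defined in the proof of Lemma~\ref{lem:point}.}
\label{tab}
\end{table}

The proof rests on the following pointwise inequality, in which $\beta,\theta,\sigma$ are taken from Table~\ref{tab}.

\begin{lem}\label{lem:point}
For $\zeta\in\C$ and $\bk,\br\in\C^{d+1}$, with $\br=\ba+i\bb$ and $\ba,\bb$ real, let
\[
\begin{split}
\mathcal L=|\bk+\eps\zeta\br|^2&-q\beta\,\Re\bigl(2\bar\zeta\,\br\cdot\bk-(1-\eps)|\zeta|^2\br\cdot\br\bigr)\\
&+\frac\theta q|\br|^{2\eps}\Bigl(|\bk|^2+\eps\frac{|\bk\cdot\bar\br|^2}{|\br|^2}\Bigr).
\end{split}
\]
Then
\begin{equation}\label{eq:point}
\mathcal L\ge|\bk|^2+2\eps\,\Im(\bar\zeta\bk)\cdot\bb-\sigma|\zeta|^2 .
\end{equation}
\end{lem}

\begin{proof}
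For $\br=0$ the last term of $\mathcal L$ is understood to be zero, and \eqref{eq:point} is trivial. So let $y=|\br|^2>0$. Define
\[
c_1=\eps-q\beta,\quad c_2=q\beta,\quad e_1=\eps^2+\beta(1-\eps^2),\quad e_2=\eps^2-\beta(1-\eps^2),
\]
and $\bc=c_1\ba+ic_2\bb$. Expanding, we find that $\mathcal L-|\bk|^2-2\eps\Im(\bar\zeta\bk)\cdot\bb$ equals
\[
2\Re(\bar\zeta\,\bk\cdot\bar\bc)+|\zeta|^2\bigl(e_1|\ba|^2+e_2|\bb|^2\bigr)+(Q\bk)\cdot\bar\bk,\qquad Q=\frac{\theta y^\eps}q(I+\eps\Pi),
\]
where $\Pi$ is the orthogonal projection onto $\C\br$. The sum of the first and third terms is at least $-|\zeta|^2(Q^{-1}\bc)\cdot\bar\bc$, and $Q^{-1}=\theta^{-1}y^{-\eps}(qI-\eps\Pi)$.

Write $|\ba|^2=\alpha y$ with $0\le\alpha\le1$. Since $\Re(\bc\cdot\bar\br)=(\alpha c_1+(1-\alpha)c_2)y$, we obtain
\[
\begin{split}
(Q^{-1}\bc)\cdot\bar\bc&\le\frac{y^{1-\eps}}\theta\bigl(\alpha c_1^2+(1-\alpha)c_2^2+\eps\alpha(1-\alpha)(c_1-c_2)^2\bigr)\\
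&\le\frac{y^{1-\eps}}\theta\bigl(\alpha n_1+(1-\alpha)n_2\bigr),\qquad n_j:=c_j^2+\frac\eps4(c_1-c_2)^2 .
\end{split}
\]
It therefore suffices that, for $j=1,2$,
\[
\sigma_j:=\sup_{y>0}\Bigl(\frac{n_j}\theta y^{1-\eps}-e_jy\Bigr)=\frac{\eps n_j}\theta\Bigl(\frac{(1-\eps)n_j}{\theta e_j}\Bigr)^{\lambda-1}\le\sigma .
\]
This is checked in Table~\ref{tab}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
By \eqref{eq:str} and \eqref{eq:vp}, both sides of \eqref{eq:weighted} are continuous on $\cH$. So we may assume that $f$ is a nonzero finite sum. We drop the subscript $s$ from $f_s$ and $\bv_s=e^{-sN}\bv$. For fixed $X$, these are polynomials in $w=e^{iT-s}$, on which $N$ acts as $\partial:=w\partial_w$. Put $\bar\partial=\bar w\partial_{\bar w}$, and let $[\Phi](s)$ denote the integral of $\Phi$ over $\Sp^1\times\Sp^d$ at height $s$. Since $\partial_s=-\partial-\bar\partial$ and $-i\partial_T=\partial-\bar\partial$, we have
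\begin{equation}\label{eq:green}
[\partial\Phi]=[\bar\partial\Phi]=-\tfrac12[\Phi]',\qquad[\partial\bar\partial\Phi]=\tfrac14[\Phi]'' .
\end{equation}

\emph{Step 1}: We introduce the quotients
\[
\zeta=\frac{Nf}f,\qquad\br=\frac\bv f=\ba+i\bb,\qquad\bk=\frac{N\bv}f,
\]
and we apply \eqref{eq:green} to
\[
\Phi_0=|f|^p,\qquad\Phi_1=|f|^p|\br|^2,\qquad\Phi_2=|f|^p\,\br\cdot\br,\qquad\Phi_3=|\bv|^p .
\]
Away from the zeros of $f$, the chain rule gives
\begin{gather*}
\partial\Phi_1=|f|^p(\bar\br\cdot\bk+\eps\zeta|\br|^2),\qquad\bar\partial\Phi_2=q|f|^p\,\bar\zeta\,\br\cdot\br,\\
\partial\bar\partial\Phi_0=q^2|f|^p|\zeta|^2,\qquad\partial\bar\partial\Phi_1=|f|^p|\bk+\eps\zeta\br|^2,\\
\partial\bar\partial\Phi_2=q|f|^p\bigl(2\bar\zeta\,\br\cdot\bk-(1-\eps)|\zeta|^2\br\cdot\br\bigr),\\
\partial\bar\partial\Phi_3=q|f|^p|\br|^{2\eps}\bigl(|\bk|^2+\eps|\bk\cdot\bar\br|^2/|\br|^2\bigr).
\end{gather*}

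The zeros cause no difficulty. For almost every $X$ there are finitely many of them. At a zero $w_0$ each $\Phi_i$ extends continuously and has gradient $O(1+|w-w_0|^{2\eps-1})$, so no point masses arise. On $|w|\le2$, the $w$-gradient and the $w$-Laplacian of $\Phi_i$ are bounded by $C(1+|f|^{2\eps-2}|\partial_wf|^2)$. This is integrable over $|w|\le2$ uniformly in $X$, as one sees by testing
\[
\eps^2|f|^{2\eps-2}|\partial_wf|^2=\partial_w\partial_{\bar w}|f|^{2\eps}
\]
against a cutoff function. Consequently each $[\Phi_i]$ is bounded and $C^1$ on $[0,\infty)$, its second derivative is in $L^1(0,\infty)$, and \eqref{eq:green} holds for almost every $s$.

We define
\[
Z=[\Phi_0],\qquad J=\Bigl[\Phi_1-\beta\Re\Phi_2+\frac\theta{q^2}\Phi_3\Bigr],\qquad U=\Bigl[\Phi_1-\frac\eps q\Re\Phi_2\Bigr].
\]
Then $Z''=4q^2[\,|f|^p|\zeta|^2]$ and $J''=4[\,|f|^p\mathcal L]$.

\emph{Step 2}: We claim that
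\begin{equation}\label{eq:null}
\bigl[\,|f|^p\bigl(|\bk|^2+2\eps\Im(\bar\zeta\bk)\cdot\bb\bigr)\bigr]=\frac{Z''}{4q^2}+\lambda U' .
\end{equation}
This is the step that uses the wave equation. With $W=|f|^{2\eps}$, integration by parts in $T$ and in $X$ gives
\begin{equation}\label{eq:ibp}
\int\overline{Df}\cdot(-i\partial_T)(W\bv)=\int\overline{NDf}\cdot W\bv=\int\overline{Nf}\;D\cdot(W\bv).
\end{equation}
To justify this, replace $W$ by $(|f|^2+\eta)^\eps$ and let $\eta\to0$. The integrands are dominated by $C(1+|f|^{2\eps-1}|Nf|)$, which is integrable for almost every $s$ by Step~1.

Put $\bn=Df/f$. Then $-i\partial_TW=\eps W(\zeta-\bar\zeta)$ and $DW=\eps W(\bn-\bar\bn)$. Using $D\cdot\bv=Nf$, we can rewrite \eqref{eq:ibp} as
\[
\bigl[\,|f|^p\bigl(\bar\bn\cdot\bk+\eps(\zeta\bar\bn-\bar\zeta\bn)\cdot\br\bigr)\bigr]=\bigl[\,|f|^p|\zeta|^2\bigr].
\]
By \eqref{eq:system}, $\bn=\bk+2\lambda\br$, so the left-hand side equals
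\[
\bigl[\,|f|^p\bigl(|\bk|^2+\eps(\zeta\bar\bk-\bar\zeta\bk)\cdot\br\bigr)\bigr]+2\lambda\Bigl[\partial\Phi_1-\frac\eps q\bar\partial\Phi_2\Bigr].
\]
Taking real parts and applying \eqref{eq:green} proves \eqref{eq:null}.

\emph{Step 3}: Multiplying \eqref{eq:point} by $|f|^p$, integrating, and using \eqref{eq:null}, we obtain
\begin{equation}\label{eq:ode}
J''-4\lambda U'\ge\frac{1-\sigma}{q^2}Z'' .
\end{equation}
Next,
\[
U=\Bigl[\,|f|^p\,\frac{|\ba|^2+(1+2\eps)|\bb|^2}q\Bigr],\qquad J\ge\bigl[\,|f|^p\bigl((1-\beta)|\ba|^2+(1+\beta)|\bb|^2\bigr)\bigr].
\]
In each of the four cases, $1/q\le\frac65(1-\beta)$ and $(1+2\eps)/q\le\frac65(1+\beta)$. Therefore $4\lambda U\le\kappa J$.

We integrate \eqref{eq:ode} against $\omega(s)=(1-e^{-\kappa s})/\kappa\ge0$. For $\varphi=J$ or $\varphi=Z$, we have $\varphi'(\infty)=0$, because $\varphi$ is bounded and $\varphi''$ is integrable. Also $U(\infty)=0$, because $\bv$ has no term of degree zero. Hence
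\[
\int_0^\infty\omega\varphi''\,ds=\varphi(0)-\int_0^\infty\kappa e^{-\kappa s}\varphi\,ds,\qquad-\int_0^\infty\omega U'\,ds=\int_0^\infty e^{-\kappa s}U\,ds .
\]
Since $4\lambda U\le\kappa J$, it follows that
\[
J(0)\ge\frac{1-\sigma}{q^2}\Bigl(Z(0)-\int_0^\infty\kappa e^{-\kappa s}Z\,ds\Bigr),
\]
and the quantity in parentheses is nonnegative because $Z''\ge0$. Finally,
\[
J(0)\le(1+\beta)\int|f|^{p-2}|\bv|^2+\frac\theta{q^2}\int|\bv|^p,
\]
while Table~\ref{tab} shows that $A\le\frac{1-\sigma}{q^2(1+\beta)}$ and $B\ge\frac\theta{q^2(1+\beta)}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let $f$ be a centred extremizer, let $\mu$ be as in Proposition~\ref{prop:abs}, and put
\[
G=\frac1S\int|f|^{p-2}|\bv|^2=\int|\br|^2\,d\mu,\qquad\br=\frac\bv f .
\]
We will bound $G$ from above and from below in terms of the law of the degree $\ell$. The two bounds will be incompatible unless $\delta=0$. The upper bound holds for every $d\ge4$.

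\begin{prop}\label{prop:upper}
For every $\gamma\ge0$,
\begin{equation}\label{eq:upper}
\bigl(q(1+\gamma^2)-2\eps\gamma\bigr)G\le\Bigl((1-\eps)(1+\gamma^2)-2\eps\gamma+\frac{\eps^3\gamma^2}4\Bigr)\delta+q\gamma^2V .
\end{equation}
\end{prop}

\begin{proof}
We apply \eqref{eq:second} to $v=P_jF=R_jf$ and $w=\gamma K_jF$, and sum over $j$. This is allowed because $f$ is centred. With $\phi=NF/f$, formula \eqref{eq:PK} reads
\[
\frac{P_jF}f=e^{iT}(X-i\br)_j,\qquad\frac{K_jF}f=e^{-iT}(\phi X+i\br)_j .
\]
Since $|X|=1$ and $X\cdot\br=0$, the sum of the left-hand sides of \eqref{eq:second} is
\[
\int\Bigl(q(1+|\br|^2)+q\gamma^2(|\phi|^2+|\br|^2)+2\eps\gamma\Re(\phi+\br\cdot\br)\Bigr)d\mu .
\]
By \eqref{eq:EL}, $\int\phi\,d\mu=\langle NF,f\rangle=\delta$, and hence $\int|\phi|^2d\mu\ge\delta^2$. So this sum is at least
\begin{equation}\label{eq:lhs}
q+q\gamma^2\delta^2+2\eps\gamma\delta+\bigl(q(1+\gamma^2)-2\eps\gamma\bigr)G .
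\end{equation}

We turn to the right-hand sides. By \eqref{eq:norms},
\begin{equation}\label{eq:rhs}
\begin{split}
\sum_j\|P_jF\|^2&=\E\,\frac{2(\ell+\lambda+1)}{\ell+2\lambda}=q+(1-\eps)\delta,\\
\sum_j\|K_jF\|^2&=\E\,\frac{2\ell(\ell+\lambda-1)}{(\ell+2\lambda)^2}=(1-\eps)\delta+q(V+\delta^2).
\end{split}
\end{equation}
Since $R_j^*=K_j(N+2\lambda-1)^{-1}$ and $\langle R_j^*f,f\rangle=0$, we have
\[
\langle K_jF,f\rangle=\langle K_jF-R_j^*f,f\rangle=-\bigl\langle K_j(N+2\lambda-1)^{-1}F,f\bigr\rangle .
\]
Write $m=\ell+2\lambda-1$. Then $4\lambda(m-\lambda)\le m^2$, and $m\ge2\lambda$ whenever $\rho\ne0$. So \eqref{eq:norms} gives
\begin{equation}\label{eq:mean}
\sum_j|\langle K_jF,f\rangle|^2\le\E\Bigl(\rho\,\frac{2(m-\lambda)}{(m+1)m^2}\Bigr)\le\E\,\frac\rho{2\lambda m}\le\frac{\eps^2}4\delta .
\end{equation}
Combining \eqref{eq:lhs}, \eqref{eq:rhs} and \eqref{eq:mean} yields \eqref{eq:upper}.
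\end{proof}

\begin{prop}\label{prop:lower}
Let $4\le d\le7$. For every $x>0$ we have $G\ge A\,\mathcal I(x)-B\delta^q$, where
\[
\mathcal I(x)=1-(1-\eps)x^\eps\Bigl(1-\delta+\frac\Theta5\Bigr)-\eps x^{\eps-1}\Bigl((1-\delta)^2+\frac{3\Theta}5\Bigr).
\]
In particular,
\begin{equation}\label{eq:lower}
G\ge A(\delta+\eps V)-B\delta^q .
\end{equation}
\end{prop}

\begin{proof}
Let $k=6/5$, $\nu=\ell/(2\lambda)$ and $\Lambda(\tau)=\E e^{-\tau\nu}$. We have $\int|f|^p=S$, while
\[
\int|f_s|^p\le S\|f_s\|^p=S\Lambda(4\lambda s)^q .
\]
Thus Theorem~\ref{thm:weighted} and \eqref{eq:vp}, after division by $S$, give
\[
G\ge A\Bigl(1-\int_0^\infty ke^{-k\tau}\Lambda(\tau)^q\,d\tau\Bigr)-B\delta^q .
\]
By concavity of $\Lambda^\eps$, we have $\Lambda^q\le(1-\eps)x^\eps\Lambda+\eps x^{\eps-1}\Lambda^2$. It remains to estimate the integrals of $\Lambda$ and $\Lambda^2$. Note that $\E(1+\nu)^{-1}=1-\delta$ and $\E\,\nu(1+\nu)^{-2}=\Theta$.

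For the first integral,
\[
\int_0^\infty ke^{-k\tau}\Lambda\,d\tau=\E\,\frac k{k+\nu}\le\E\Bigl(\frac1{1+\nu}+\frac{(k-1)\nu}{(1+\nu)^2}\Bigr)=1-\delta+\frac\Theta5 .
\]
The second integral is the expectation of $k/(k+\nu+\nu')$, where $\nu'$ is an independent copy of $\nu$. With $y=(1+\nu')/(1+\nu)$, we have
\[
(1+\nu+\nu')\Bigl(\nu y+\frac{\nu'}y\Bigr)=\nu+\nu'+\nu\nu'\Bigl(2+y+\frac1y\Bigr)\ge\nu+\nu'+4\nu\nu' .
\]
Since $0\le k-1\le k/4$, it follows that
\[
\begin{split}
\frac k{k+\nu+\nu'}-\frac1{(1+\nu)(1+\nu')}&=\frac{k\nu\nu'+(k-1)(\nu+\nu')}{(k+\nu+\nu')(1+\nu)(1+\nu')}\\
&\le\frac k4\Bigl(\frac\nu{(1+\nu)^2}+\frac{\nu'}{(1+\nu')^2}\Bigr).
\end{split}
\]
So the second integral is at most $(1-\delta)^2+3\Theta/5$, which proves the first assertion. For \eqref{eq:lower}, observe that
\[
\mathcal I(1)=\delta+\eps\delta(1-\delta)-\frac{1+2\eps}5\Theta\ge\delta+\eps V,
\]
because $\eps\ge1/3$.
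\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that a centred extremizer is constant. Assume for a contradiction that $\delta>0$.

\emph{The cases $d=4,5,6$}. We take $\gamma=1/3$ in \eqref{eq:upper}, which becomes
\[
(10+4\eps)G\le\bigl(10-16\eps+\eps^3/4\bigr)\delta+qV .
\]
Using $\delta^q\le\delta$ in \eqref{eq:lower}, we obtain
\[
\begin{array}{ll}
d=4:\quad&0.165\,\delta+0.160\,V\le G\le0.132\,V,\\
d=5:&0.237\,\delta+0.166\,V\le G\le0.170\,\delta+0.125\,V,\\
d=6:&0.319\,\delta+0.164\,V\le G\le0.312\,\delta+0.121\,V .
\end{array}
\]
Each of these is impossible.

\emph{The case $d=7$, $\delta\le0.512$}. Here $\delta^{4/3}\le0.8\,\delta$. Thus \eqref{eq:lower}, and \eqref{eq:upper} with $\gamma=2/5$, give
\[
0.4038\,\delta+0.1623\,V\le G\le0.397\,\delta+0.1667\,V .
\]
So $0.0068\,\delta\le0.0044\,V$, which contradicts $V\le\delta$.

\emph{The case $d=7$, $\delta\ge0.512$}. With $\gamma=1/2$, inequality \eqref{eq:upper} gives
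\[
G\le0.377\,\delta+\tfrac14\delta(1-\delta)-\tfrac14\Theta .
\]
With $x=27/64$, Proposition~\ref{prop:lower} gives
\[
G\ge0.487\Bigl(1-\frac{1-\delta}2-\frac{16}{27}(1-\delta)^2-\frac{41}{90}\Theta\Bigr)-0.104\,\delta^{4/3}.
\]
Since $0.487\cdot\frac{41}{90}<\frac14$ and $\Theta\ge0$, these imply $\Psi(\delta)\le0$, where
\[
\Psi(\delta)=0.487\Bigl(1-\frac{1-\delta}2-\frac{16}{27}(1-\delta)^2\Bigr)-0.104\,\delta^{4/3}-0.377\,\delta-\frac{\delta(1-\delta)}4 .
\]
The function $\Psi$ is concave, because $0.487\cdot\frac{16}{27}>\frac14$. Moreover $\Psi(1)=0.006$ and
\[
\Psi(0.512)>0.2994-0.0426-0.1931-0.0625>0 .
\]
Hence $\Psi>0$ on $[0.512,1]$, which is again a contradiction.

\emph{Conclusion}. By Theorem~\ref{thm:compact} an extremizer $f$ exists. For any such $f$, Lemma~\ref{lem:centre} provides $\Gamma_n\in\mathcal G$ such that $\Gamma_nf$ converges to a centred extremizer, which must be a unimodular constant $c$. Therefore $S=1$. Moreover $\|f-\Gamma_n^{-1}c\|\to0$, so $f\in\bM$ by (a) and (b). Conversely, (a) shows that every element of $\bM$ gives equality. By \eqref{eq:penrose}, the optimal constant satisfies $\mathcal C_d^p=\pi|\Sp^d|\,(\lambda|\Sp^d|)^{-q}$, which is the stated value.
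\end{proof}

\begin{rem}\label{rem:limit}
Lemma~\ref{lem:centre}, Proposition~\ref{prop:upper} and the identity \eqref{eq:null} hold for every $d\ge4$. Letting $\delta\to1$ in \eqref{eq:upper} with $\gamma=1$ gives $G\le3-p+\eps^3/8$, which is the precise form of \eqref{eq:heur}. The restriction $d\le7$ comes from the lower bound. For $d\ge8$ we have not found parameters in Lemma~\ref{lem:point} for which the two bounds are incompatible.
\end{rem}

\section{Proof of Theorem \ref{thm:stab}}

The upper bound is a case of the abstract bound in \cite[\S2]{Neg}. This states that a bounded operator $\mathcal T$ from a Hilbert space into $L^p$, $1<p<\infty$, satisfies
\[
\|\mathcal T\|^2\|f\|^2-\|\mathcal Tf\|_p^2\le\|\mathcal T\|^2\dist\bigl(f,\{v:\|\mathcal Tv\|_p=\|\mathcal T\|\|v\|\}\bigr)^2 .
\]

For the lower bound we argue as in \cite[\S5]{Neg}; the local computation is also in \cite{GN}. If the bound fails, there are unit vectors $f_n\notin\bM$ with
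\begin{equation}\label{eq:contra}
\frac{\|f_n\|^2-\|f_n\|_p^2}{\dist(f_n,\bM)^2}\to0 .
\end{equation}
Since $\dist(f_n,\bM)\le1$, this is an extremizing sequence. By Theorems~\ref{thm:compact} and~\ref{thm:main}, $\dist(f_n,\bM)\to0$ along a subsequence. By (b), the distance is attained. The quotient in \eqref{eq:contra} is invariant under $\mathcal G$ and under nonzero scalars, so by (a) we may assume that
\[
f_n=1+h_n,\qquad\|h_n\|=\dist(f_n,\bM)\to0 .
\]
By minimality, $h_n$ is orthogonal to the constants and to the vectors $(cP_j-\bar cK_j)1=2\lambda c\,e^{iT}X_j$. So $h_n$ contains only degrees $\ell\ge2$. In particular $\int h_n=\int h_n^2=0$, and $\int|h_n|^2\le\|h_n\|^2/(1+2\eps)$. The functional $\int|f|^p$ is $C^2$ on $L^p$, and Taylor's formula gives
\[
\|1+h_n\|_p^2=1+q\int|h_n|^2+o(\|h_n\|^2).
\]
Therefore
\[
\|f_n\|^2-\|f_n\|_p^2\ge\Bigl(1-\frac q{1+2\eps}-o(1)\Bigr)\|h_n\|^2=\Bigl(\frac2{d+3}-o(1)\Bigr)\|h_n\|^2,
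\]
which contradicts \eqref{eq:contra}. \qed

\medskip

We finish with the full wave equation. For real data $(g_0,g_1)\in\dot H^{1/2}\times\dot H^{-1/2}$ and $\vartheta\in\R$, consider the phase-shifted solutions
\[
u_\vartheta=\cos(t\sqrt{-\Delta}+\vartheta)g_0+\frac{\sin(t\sqrt{-\Delta}+\vartheta)}{\sqrt{-\Delta}}g_1 .
\]
Thus $u_0$ is the solution with data $(g_0,g_1)$.

\begin{cor}\label{cor:real}
Let $4\le d\le7$ and $\gamma_p=\frac1{2\pi}\int_0^{2\pi}|\cos\vartheta|^p\,d\vartheta$. Then
\[
\frac1{2\pi}\int_0^{2\pi}\|u_\vartheta\|_{L^p(\R^{1+d})}^p\,d\vartheta\le\gamma_p\,\mathcal C_d^p\,\|(g_0,g_1)\|_{\dot H^{1/2}\times\dot H^{-1/2}}^p,
\]
with equality if and only if $g:=g_0-i(-\Delta)^{-1/2}g_1$ belongs to $\bM$.
\end{cor}

\begin{proof}
We have $u_\vartheta=\Re(e^{i\vartheta}e^{it\sqrt{-\Delta}}g)$ and $\|g\|_{\dot H^{1/2}}=\|(g_0,g_1)\|_{\dot H^{1/2}\times\dot H^{-1/2}}$. The left-hand side thus equals $\gamma_p\|e^{it\sqrt{-\Delta}}g\|_{L^p}^p$, and Theorem~\ref{thm:main} applies.
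\end{proof}

For odd $d$, the constant $\gamma_p\mathcal C_d^p$ is the one conjectured by Foschi for $\|u_0\|_{L^p}^p$ alone. We do not prove that the average can be removed. For even $d$, the result of \cite{Neg} shows that Foschi's data cease to be extremal once it is removed.

\end{document}
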